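# Periodic Flats in Helly Groups: Powers, Parallels, and Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that an infinite group acting properly and cocompactly on a Helly graph contains either a strongly contracting element or a subgroup isomorphic to $\mathbb Z^2$. This solves the flat closing problem for Helly groups of higher rank, where "higher rank" means that no element is strongly contracting. It follows that a Helly group with no $\mathbb Z^2$ subgroup is virtually cyclic or acylindrically hyperbolic. The proof needs no classification of the spaces of higher rank. It rests on a relation between normal forms, powers and centralizers, known from Garside groups, which restricts the rates at which an element with virtually cyclic centralizer can move away from a point.

**Contents**

1. Introduction
2. Powers and parallels
3. Rank

## 1 Introduction

The flat torus theorem, which dates from the early 1970's, says that a subgroup $\mathbb Z^2$ of the fundamental group of a closed nonpositively curved manifold preserves a flat plane in the universal cover. The converse is the *flat closing problem*: must a nonpositively curved group which is not hyperbolic contain $\mathbb Z^2$? It was raised for singular spaces by Gromov [Gr], and it has since been asked for every notion of nonpositive curvature.

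The classical positive answers concern higher rank, that is, groups in which no element behaves like an isometry of a hyperbolic space. This leads to the following question.

**The closing problem in higher rank.** Let $G$ be an infinite nonpositively curved group with no element of rank one. Does $G$ contain $\mathbb Z^2$?

The answer is yes for manifolds [Ba, PR], for the two-dimensional complexes studied by Ballmann and Brin [BB], and for CAT(0) cube complexes, by the work of Caprace and Sageev [CS]. In each case one first proves *rank rigidity*: the space is a product, a symmetric space or a building. Periodic flats are then found using that structure (see also [CC, CZ]). For general CAT(0) groups rank rigidity is a conjecture [BBu]. For Helly groups, which form a large combinatorial class containing the cocompactly cubulated groups, we know of no such classification and of no earlier answer to the question.

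Here the question is answered for all Helly groups. Some notation is needed before the method can be described. A reader who knows Helly graphs may go directly to §1.4.

### 1.1 Helly groups

A connected graph $X$ is identified with its vertex set, endowed with the path metric $d$. Balls are closed and have integer radii, so $B(y,r)$ meets $B(y',r')$ if and only if $d(y,y')\le r+r'$. The graph is *Helly* if every family of pairwise intersecting balls has a common vertex. A *Helly group* is a group acting on a Helly graph with finite vertex stabilizers and finitely many orbits of vertices and edges.

**Example 1:** The group $\mathbb Z^n$, acting on itself with the $\ell^\infty$ metric. More generally, any group acting properly and cocompactly on a CAT(0) cube complex.

**Example 2:** Hyperbolic groups, finitely presented graphical $C(4)$–$T(4)$ groups, and uniform lattices in buildings of type $\widetilde C_n$ [La, CCGHO].

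**Example 3:** Garside groups and Artin groups of FC type [HuO].

For the rest of the paper $G$ is an infinite Helly group, acting in this way on $X$.

### 1.2 Normal paths in Helly graphs

The paths defined below are, up to orientation and minor conventions, the normal clique-paths of [CCGHO]. They generalize the normal cube paths of [NR], and related paths appear in [HO]. We need some exact inequalities, so proofs are included.

A *round clique* is a nonempty intersection of balls which has diameter at most 1. Let $V$ be the set of round cliques, with the Hausdorff distance, also denoted $d$. Singletons are round cliques, so $X\subset V$. Note that
$$d(y,\sigma)=\max_{s\in\sigma}d(y,s)\qquad (y\in X,\ \sigma\in V).$$

**Lemma 1.1.** *Let $\sigma_1,\dots,\sigma_k\in V$, and let $r_i\geq 0$ be integers with $d(\sigma_i,\sigma_j)\le r_i+r_j$. Then some $\rho\in V$ satisfies $d(\rho,\sigma_i)\le r_i$ for all $i$.*

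*Proof.* The balls $B(y,d(y,\sigma_i)+r_i)$, for all $y\in X$ and all $i$, intersect pairwise. Let $e$ be a common vertex, and put
$$f(y)=\max\{d(y,e),\ \max_i\,(d(y,\sigma_i)-r_i)\},\qquad \rho=\bigcap_{y\in X}B(y,f(y)).$$
Then $e\in\rho$, and $f(y)\le d(y,\sigma_i)+r_i$ for all $y$ and $i$.

If $q\in\rho$, then $B(q,r_i)$ meets every ball containing $\sigma_i$, so it meets $\sigma_i$. If $s\in\sigma_i$, then $B(s,r_i)$ meets every $B(y,f(y))$, so it meets $\rho$. Hence the Hausdorff distance from $\rho$ to $\sigma_i$ is at most $r_i$.

In particular $d(q,\sigma_i)\le r_i+1$ for $q\in\rho$. For $q=e$ this gives $f(e)\le1$, so $d(q,e)\le1$ for all $q\in\rho$. Then $f(q)\le 1$ for all $q\in \rho$, and $\rho$ is a clique. ∎

Thus $V$ is a Helly graph, on which $G$ acts properly and cocompactly. Let $\beta_R$ be the largest cardinality of a ball of radius $R$ in $V$.

**Definition 1.2.** Let $\sigma,\tau\in V$ and $r\ge1$, and suppose that $d(s,\tau)\le r+1$ for all $s\in\sigma$. The *step* from $\sigma$ towards $\tau$ is the set $[\sigma,\tau]_r$ of vertices $e\in X$ such that $d(e,\tau)\le r$ and
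$$d(e,y)\le\max\{d(y,\sigma),\ d(y,\tau)-r\}\quad\text{for all } y\in X.\tag{1}$$

Informally, the step moves away from a vertex $y$ only when it is forced to. Write $N(\sigma)=\{y\in X: d(y,\sigma)\le1\}$.

**Lemma 1.3.**

(a) *$[\sigma,\tau]_r$ is a round clique contained in $N(\sigma)$. It equals $\sigma$ if $d(s,\tau)\le r$ for all $s\in\sigma$.*

(b) *$d([\sigma,\tau]_r,[\sigma',\tau']_r)\le\max\{d(\sigma,\sigma'),d(\tau,\tau')\}$.*

(c) *If $d(s,\tau)=r+1$ for some $s\in\sigma$, then $[\sigma,\tau]_r$ is determined by $\sigma$ and the restriction of $d(\cdot,\tau)-r$ to $N(\sigma)$.*

*Proof.* (a) The step is the intersection of the balls $B(t,r)$, $t\in\tau$, and the balls given by (1). These intersect pairwise, so it is nonempty. Taking $y\in\sigma$ in (1) shows that it lies in $N(\sigma)$. Taking $y$ in the step itself then shows that it is a clique. Under the last hypothesis the right side of (1) is $d(y,\sigma)$, so (1) says that $e\in\sigma$.

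(b) Let $m$ be the maximum and $e\in[\sigma,\tau]_r$. Then $B(e,m)$ meets each ball defining $[\sigma',\tau']_r$, so it meets $[\sigma',\tau']_r$. The roles can be exchanged.

(c) In this case the right side $k$ of (1) is at least 1 for every $y$. The balls $B(y,k-1)$, $B(s,1)$ for $s\in\sigma$, and $B(t,r+1)$ for $t\in\tau$ intersect pairwise. So $y$ is within $k-1$ of some $y'\in N(\sigma)$ with $d(y',\tau)\le r+1$. Therefore (1) is equivalent to $d(e,y')\le1$ for all such $y'$. Together with (a), this proves the claim. ∎

**Definition 1.4.** A sequence $(\sigma_i)$ in $V$, indexed by an interval of $\mathbb Z$, is a *normal path* if:

1. $d(s,t)=j-i$ whenever $s\in\sigma_i$, $t\in\sigma_j$ and $j-i\in\{1,2\}$.
2. $\sigma_i=[\sigma_{i-1},\sigma_{i+1}]_1$ for every interior index $i$.

A normal path indexed by $\mathbb Z$ is a *line*. A normal path of length one is an *edge*.

Normality is checked on triples of consecutive terms. Hence two normal paths with a common edge can be *spliced*: follow the first up to that edge, and the second afterwards.

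**Proposition 1.5.** *Let $(\sigma_i)$ be a normal path, and let $i\le j\le k$.*

(a) *If $y\in X$ and $d(y,\sigma_j)>d(y,\sigma_i)$, then $d(y,\sigma_k)=d(y,\sigma_j)+k-j$.*

(b) *If $y\in V$ and $d(y,\sigma_j)\ge d(y,\sigma_i)+3$, then $d(y,\sigma_k)\ge d(y,\sigma_j)+k-j-2$.*

(c) *If $s\in\sigma_i$ and $i<j$, then $d(s,\sigma_j)=j-i$. Lines are geodesics of $V$.*

*Proof.* By (1), $d(y,\sigma_l)\le\max\{d(y,\sigma_{l-1}),d(y,\sigma_{l+1})-1\}$ for $y\in X$. So each increase of the sequence $d(y,\sigma_l)$ is followed by another, which gives (a). For (b), replace $y$ by one of its vertices; this changes each distance by at most 1. The first part of (c) follows from (a) and condition 1. On a line, every $t\in\sigma_j$ then satisfies $d(s,t)\ge d(s,\sigma_{j+1})-1=j-i$. ∎

**Proposition 1.6.**

(a) *If $\sigma_0,\dots,\sigma_n$ is normal, then $\sigma_i=[\sigma_{i-1},\sigma_n]_{n-i}$ for $0<i<n$.*

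(b) *Suppose that $d(s,\tau)=n$ for all $s\in\sigma_0$, and put $\sigma_i=[\sigma_{i-1},\tau]_{n-i}$ for $0<i<n$. Then $\sigma_0,\dots,\sigma_{n-1}$ is normal. If $\tau\in X$, it remains normal when $\tau$ is appended. In particular, any two vertices of $X$ are joined by a normal path which is a geodesic.*

(c) *If $(\sigma_i)$ and $(\sigma'_i)$ are normal paths indexed by $[0,n]$, then $d(\sigma_i,\sigma'_i)\le\max\{d(\sigma_0,\sigma'_0),d(\sigma_n,\sigma'_n)\}$ for all $i$. In particular, a normal path is determined by its length and its endpoints.*

*Proof.* (a) By Lemma 1.3(c) it suffices to show that $d(y,\sigma_n)=d(y,\sigma_{i+1})+n-i-1$ for $y\in N(\sigma_{i-1})$. If $d(y,\sigma_{i+1})\ge2$, this is Proposition 1.5(a). Otherwise it follows from the triangle inequality and the bound $d(y,\sigma_n)\ge n-i$, which is given by Proposition 1.5(c).

(b) By induction, $d(e,\tau)=n-i$ for all $e\in\sigma_i$. This gives condition 1. Let $i+1<n$ and $y\in N(\sigma_{i-1})$, so that $d(y,\tau)\ge n-i$. Two applications of (1) give
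$$d(y,\sigma_{i+1})\le\max\{1,\ d(y,\tau)-(n-i-1)\}=d(y,\tau)-(n-i-1).$$
The triangle inequality gives the opposite bound. Condition 2 now follows from Lemma 1.3(c). When $\tau$ is appended, it holds at $i=n-1$ by definition.

(c) This follows by induction from (a) and Lemma 1.3(b). ∎

### 1.3 Elements of rank one

An element $g\in G$ is *strongly contracting*, or of *rank one*, if for some $x\in X$ the following hold:

- The map $k\mapsto g^kx$ is a quasi-isometric embedding of $\mathbb Z$.
- There is a constant $C$ such that, whenever $d(y,y')\le d(y,\langle g\rangle x)$, the points of $\langle g\rangle x$ nearest to $y$ are within $C$ of those nearest to $y'$.

Such an element is Morse, and for Helly groups the converse holds by work of Sisto and Zalloum [SZ]. A group acting properly with a strongly contracting element is virtually cyclic or acylindrically hyperbolic [BBF, Os].

### 1.4 A strategy for closing flats and a summary of the results

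The main result is Theorem 3.10: **every infinite Helly group contains a strongly contracting element or a subgroup isomorphic to $\mathbb Z^2$.**

The starting point is the paper [BGG] of Birman, Gebhardt and González-Meneses. They show that, in a Garside group, the initial part of the normal form of a power is the conjugating element for iterated cycling [BGG, Theorem 2.9]. A full turn of the cycling orbit yields a commuting element, and a rigid power exists exactly when this element is commensurable with the original one modulo the center [BGG, Theorem 3.21]. Read in the opposite direction, this is a way to produce commuting elements: it is enough to find an element whose powers have normal forms that stray from its orbit. We also use their observation that finite data attached to longer and longer products vary monotonically, and so reach an "absolute" value [BGG, §2.3].

The proof has four steps.

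I. **Powers.** If $g$ has virtually cyclic centralizer, its orbit cannot recede from a point at a rate strictly between $0$ and its translation length (§2.1).

II. **Parallels.** We study the *sheet* of all lines parallel to a generic line. It is a Helly graph, and each bounded part of it is determined by a finite segment of the line (§§2.2–2.3).

III. **Thin sheets.** If the sheet stays near the line, a segment of the line closes up to an element which is strongly contracting or has a large centralizer (§3.1).

IV. **Thick sheets.** Otherwise a staircase in the sheet closes up to an element which violates I (§§3.2–3.3).

Several tools come from elsewhere. Lemma 2.1 is also the argument by which Gersten and Short show that centralizers in biautomatic groups are rational [GS]. Section 2.2 adapts the entropy gap and the magic words of symbolic dynamics [LM, §§4.4, 9.1]. Lemma 3.6 is a form of the finiteness of cone types, due to Cannon for hyperbolic groups and treated more generally by Lang [La]. Normal forms were used to construct elements with hyperbolic behavior in specific groups in [CW, Ca].

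The flat closing problem for Helly groups that *do* contain an element of rank one is not settled here. Two further questions are left open.

**Open question 1:** Does Theorem 3.10 hold for all biautomatic groups?

**Open question 2:** Does a Helly group which is quasi-isometric to a product of $k$ unbounded graphs contain $\mathbb Z^k$? The case $k=2$ is in Corollary 3.12.

## 2 Powers and parallels

**An example:** Let $X=\mathbb Z^2$, and let $g$ be the translation by $(m,n)$, with $0<m<n$. Its translation length is $n$. The normal path from $0$ to $g^k0$ runs vertically to $(0,k(n-m))$ and then diagonally, so it strays far from the orbit of $g$. This can be detected by distances alone: if $y$ is far to the left, then $d(y,g^k0)$ grows for a long time at the intermediate rate $m$.

We shall see that an intermediate rate always forces a large centralizer. A flat by itself does not suffice, since Wise's anti-tori are flats which contain the axis of an element and are not periodic [Wi].

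### 2.1 Normal paths to the powers of $g$

Let $\|g\|=\lim_k d(x,g^kx)/k$ denote the translation length of $g$. By subadditivity, $d(x,g^kx)\ge|k|\,\|g\|$. We call $g$ *isolated* if it has infinite order and $\langle g\rangle$ has finite index in the centralizer $Z(g)$.

**Lemma 2.1.** *Let $g\in G$, $x\in X$, and $M=\{v\in V: d(v,gv)\le d(x,gx)\}$. Then $M$ is a finite union of $Z(g)$-orbits, and it contains the normal path from $g^ix$ to $g^kx$ for all $i,k\in\mathbb Z$.*

*Proof.* If $\gamma$ is that path, then $g\gamma$ is a normal path of the same length. Proposition 1.6(c) gives $\gamma\subset M$.

Write the elements of $M$ as $hv_0$, with $v_0$ in a finite set of orbit representatives. Then $h^{-1}gh$ moves $v_0$ a bounded distance, so it takes finitely many values. Each value determines the coset $Z(g)h$. ∎

**Lemma 2.2.** *If $G$ contains no $\mathbb Z^2$, then every element of infinite order is isolated.*

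*Proof.* We use four published facts. Helly groups are biautomatic [CCGHO]. The centralizer of an element of a biautomatic group is biautomatic [GS]. The quotient of a biautomatic group by a central subgroup is biautomatic [Mo]. An infinite automatic group has an element of infinite order [E, Example 2.5.12].

So if $Z(g)/\langle g\rangle$ is infinite, it has an element of infinite order. A lift of that element and $g$ generate $\mathbb Z^2$. ∎

**Theorem 2.3.** *Let $g$ be isolated and $p\in V$. There is a constant $C$ such that, for all $y\in V$ and all integers with $i\le j\le k$ or $i\ge j\ge k$,*
$$d(y,g^jp)\ge d(y,g^ip)+C\quad\Longrightarrow\quad d(y,g^kp)\ge d(y,g^jp)+|k-j|\,\|g\|-C.$$

*Proof.* Moving $p$ only changes $C$, so assume $p\in X$. By Lemma 2.1, the normal path from $g^ip$ to $g^kp$ lies within a distance $c_0$ of $\langle g\rangle p$, where $c_0$ does not depend on $i$ and $k$.

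Assign to each point of the path an exponent $l$ such that $g^lp$ is within $c_0$ of it, using $i$ and $k$ for the endpoints. Consecutive exponents differ by a bounded amount, since only finitely many powers of $g$ move $p$ by at most $2c_0+1$. Hence the path has a point $q$ within a uniform distance $c$ of $g^jp$.

If $d(y,g^jp)\ge d(y,g^ip)+c+3$, then Proposition 1.5(b) gives
$$d(y,g^kp)\ge d(y,q)+d(q,g^kp)-2\ge d(y,g^jp)+|k-j|\,\|g\|-2c-2.\qquad ∎$$

**Corollary 2.4.** *Let $g$ be isolated, $p\in V$, and $0<\alpha<\|g\|$. There is a bound, independent of $y\in V$, on the length of an interval on which $k\mapsto d(y,g^kp)$ stays within 2 of an affine function of slope $\pm\alpha$.*

*Proof.* Let $i$ be the end of the interval where the affine function is smaller, and let $k$ be the other end. If the interval is long enough, take $j$ in it with $|j-i|=\lceil (C+4)/\alpha\rceil$. Theorem 2.3 gives $|k-j|\,\|g\|-C\le|k-j|\,\alpha+4$, which bounds $|k-j|$. ∎

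### 2.2 Generic lines and absolute segments

Consider the following finite directed multigraph. Its vertices are the $G$-orbits of edges, in the sense of Definition 1.4. The number of arrows from $[e]$ to $[e']$ is the number of edges in the orbit $[e']$ that can follow $e$ in a normal path.

By a *component* we mean a strongly connected component of this multigraph. A normal path *lies in* a component $\mathcal C$ if the orbits of all its edges do. Let $\lambda_{\mathcal C}$ be the spectral radius of the adjacency matrix of $\mathcal C$, and let $\lambda$ be the largest of these numbers. There are arbitrarily long normal paths, so $\lambda\ge1$. Call $\mathcal C$ *maximal* if $\lambda_{\mathcal C}=\lambda$.

**Lemma 2.5.** *Let $\mathcal C$ be a component containing a cycle. The number of orbits of normal paths of length $n$ in $\mathcal C$ lies between two positive multiples of $\lambda_{\mathcal C}^n$. If $w$ is a finite normal path in $\mathcal C$, the number of those containing no translate of $w$ is $o(\lambda_{\mathcal C}^n)$.*

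*Proof.* Let $v$ be a positive Perron eigenvector. Prolong a path in $\mathcal C$ at random, passing from $e$ to an admissible edge $e'$ with probability $v(e')/(\lambda_{\mathcal C}v(e))$. Every prolongation of length $n$ has probability comparable to $\lambda_{\mathcal C}^{-n}$. Since stabilizers are finite, this gives the first claim.

From every edge, some prolongation of bounded length contains a translate of $w$. So the probability of avoiding all such translates tends to 0. ∎

**Definition 2.6.** A line is *generic* if it lies in a maximal component $\mathcal C$, and every finite normal path in $\mathcal C$ has translates occurring in it arbitrarily far in both directions. A line $\ell$ is *periodic* if $\ell(t+n)=g\ell(t)$ for some $g\in G$, some $n>0$ and all $t$.

Generic lines exist by strong connectivity. Splicing two generic lines gives a generic line.

For lines $\ell,\ell'$ put $d(\ell,\ell')=\sup_t d(\ell(t),\ell'(t))$. The *sheet* $Y(\ell)$ is the set of lines at finite distance from $\ell$, and $Y_R(\ell)$ is its ball of radius $R$ about $\ell$. The *shift* $(S\ell)(t)=\ell(t+1)$ is an isometry of every sheet. By the uniqueness in Proposition 1.6(c),
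$$|Y_R(\ell)|\le\beta_R^2.$$

Let $w:[-T,T]\to V$ be a normal path, with $T\geq 1$. Its *$R$-core* is the set of edges $(w'(0),w'(1))$, where $w':[-T,T]\to V$ ranges over the normal paths with $d(w(t),w'(t))\le R$ for all $t$. This finite set can only shrink when $w$ is prolonged.

**Definition 2.7.** A normal path $w$ in $\mathcal C$ is an *$R$-absolute segment* if its $R$-core has the least cardinality among those of all normal paths in $\mathcal C$.

Translates of $w$, and symmetric prolongations of $w$ inside $\mathcal C$, are then $R$-absolute too. The name is explained by the next lemma.

**Lemma 2.8.** *Let $\ell_1,\ell_2$ be lines in $\mathcal C$ which agree on an interval $J$, possibly unbounded or reduced to a point. Suppose that they share an $R$-absolute segment centered at each finite endpoint of $J$. Then every line in $Y_R(\ell_1)$ agrees on $J$ with some line in $Y_R(\ell_2)$.*

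*Proof.* Let $t$ be a finite endpoint, and let $w$ be the segment centered at $t$. All longer segments of $\ell_2$ centered at $t$ have the same $R$-core as $w$, by minimality. By compactness, every edge of this core is the edge $(\ell'(t),\ell'(t+1))$ of some $\ell'\in Y_R(\ell_2)$.

Now a line in $Y_R(\ell_1)$ passes through the core at time $t$. So at each finite endpoint of $J$ it can be spliced with a line of $Y_R(\ell_2)$. ∎

### 2.3 The sheet of a generic line

**Proposition 2.9.** *In any sheet, a finite family of balls $B(\ell_i,r_i)$ with $d(\ell_i,\ell_j)\le r_i+r_j$ has a common line. In particular, a sheet is a connected graph whose path metric is $d$.*

*Proof.* Fix a large $T$. By Lemma 1.1, choose $v\in V$ within $r_i$ of $\ell_i(T)$ for all $i$. Then choose $u\in V$ within $r_i$ of $\ell_i(-T)$ for all $i$, and within $2T$ of $v$. Define
$$\sigma_{-T}=[u,v]_{2T},\qquad \sigma_t=[\sigma_{t-1},v]_{T-t}\quad(-T<t<T).$$
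The same recursion, applied to $\ell_i(-T)$ and $\ell_i(T)$, reproduces $\ell_i$, by Lemma 1.3(a) and Proposition 1.6(a). So $d(\sigma_t,\ell_i(t))\le r_i$ by Lemma 1.3(b).

Since $\ell_1$ is a geodesic, $\sigma_t\ne\sigma_{t-1}$ for some $t\le -T+2r_1+1$. Then some $s\in\sigma_{t-1}$ has $d(s,v)=T-t+1$, and hence every $e\in\sigma_t$ has $d(e,v)=T-t$. By Proposition 1.6(b), the sequence is normal from time $t$ on. A subsequential limit as $T\to\infty$ is the required line. ∎

**Proposition 2.10.**

(a) *If $\ell$ is generic or periodic, then any two lines of $Y(\ell)$ stay at constant distance from each other.*

(b) *If $\ell$ is generic, then every line of $Y(\ell)$ is generic.*

*Proof.* (a) By Proposition 1.6(c), the distance between two lines of $Y(\ell)$ at time $t$ is an eventually monotone function of $t$. It is bounded, so it is eventually constant. As $Y_R(\ell)$ is finite, there is a time after which no two lines of $Y_R(\ell)$ change their distance.

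Suppose that some pair in $Y_R(\ell)$ changes its distance between times $t$ and $t+1$. If $\ell$ is periodic, translating by a power of the period gives such a pair at arbitrarily late times. If $\ell$ is generic, choose an interval $J$ containing $t$ and $t+1$, with $R$-absolute segments of $\ell$ centered at its ends. This piece of $\ell$ has translates arbitrarily far in the future, so Lemma 2.8 again gives such a pair at arbitrarily late times. Both cases are contradictory.

(b) Each of the finitely many lines in $Y_R(\ell)$ changes component only finitely often. By the same recurrence argument, none of them ever does. So $\ell'\in Y_R(\ell)$ lies in a single component $\mathcal C'$.

A segment of $\ell'$ determines the simultaneous segment of $\ell$ up to $\beta_R^2$ possibilities. Hence there is $c>0$ such that every half of $\ell'$ contains at least $c\lambda^n$ orbits of segments of length $n$, for all $n$. By Lemma 2.5, $\mathcal C'$ is maximal, and every half of $\ell'$ contains a translate of every finite normal path in $\mathcal C'$. ∎

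**Remark:** In the sheet of a generic or periodic line, we therefore have
$$d(c(s),e(t))=d(S^sc,S^te)\tag{2}$$
for all lines $c,e$ and all times $s,t$. In particular, two lines of the sheet which agree at one time are equal.

## 3 Rank

**Definition 3.1.** The sheet $Y(\ell)$ is *thin*, with constant $C_0$, if each of its lines is within $C_0$ of some shift $S^j\ell$. If there is no such constant, it is *thick*.

### 3.1 A thin sheet yields a contracting element

**Proposition 3.2.** *If some generic line has a thin sheet, then so does some periodic line.*

*Proof.* Let $\ell_0$ be generic, with a thin sheet of constant $C_0$, and put $R=C_0+1$. After a shift, we can assume that $\ell_0|_{[-T,T]}$ is $R$-absolute, with $T\ge2C_0+1$. There are $g\in G$ and $n>2T$ such that $\ell_0(t+n)=g\ell_0(t)$ for $|t|\le T$. Define $\ell(t+kn)=g^k\ell_0(t)$ for $0\le t<n$. This is a periodic line in the same component, and it agrees with $\ell_0$ on $[-T,n+T]$.

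Suppose that $Y(\ell)$ is not thin with constant $C_0$. It is connected and invariant under $S$, so it contains a line $\ell'$ with
$$d(\ell',\ell)=\min_j d(\ell',S^j\ell)=R.$$
By Lemma 2.8, $\ell'(0)$ lies on a line of $Y_R(\ell_0)$. So $d(\ell'(0),\ell_0(j))\le C_0$ for some $j$, and necessarily $|j|\le2C_0+1$. Then $\ell_0(j)=\ell(j)$, and (2) gives $d(\ell',S^j\ell)\le C_0$, a contradiction. ∎

In the next two results $\ell$ is a line with $\ell(t+n)=g\ell(t)$, whose sheet is thin with constant $C_0$.

**Lemma 3.3.** *For every $R$ there is $T(R)$ with the following property. If $u,v\in X$ are within $R$ of $\ell(a)$ and $\ell(b)$ respectively, and $a+T(R)\le t\le b-T(R)$, then the normal path from $u$ to $v$ passes within $C_0$ of $\ell(t)$.*

*Proof.* Suppose not. By periodicity there are counterexamples with $t$ fixed, $a\to-\infty$ and $b\to\infty$. Start each path at time $a$. It ends at a time within $2R$ of $b$, so at time $b-2R$ it is within $7R$ of $\ell(b-2R)$. By Proposition 1.6(c), it stays within $7R$ of $\ell$ throughout $[a,b-2R]$.

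A subsequence converges to a line of $Y(\ell)$ which does not pass within $C_0$ of $\ell(t)$. This contradicts thinness. ∎

**Theorem 3.4.** *If $g$ is isolated, then it is strongly contracting.*

*Proof.* For $y\in X$ let $D_y(t)=d(y,\ell(t))$. Let $\delta(y)$ be the minimum of $D_y$, attained at a time $\pi(y)$. Since $\|g\|=n$, Theorem 2.3 provides $C_1$ such that, whenever $t$ lies between $t'$ and $t''$,
$$D_y(t)\ge D_y(t')+C_1\quad\Longrightarrow\quad D_y(t'')\ge D_y(t)+|t''-t|-C_1.\tag{3}$$

*Step 1. There is $T_1$ such that, for all $y$ and $t$,*
$$D_y(t)\ge\delta(y)+|t-\pi(y)|-T_1.\tag{4}$$

Put $R=C_0+C_1$, $T=T(R+1)$ and $T_1=2T+4R+2$, and write $\delta=\delta(y)$. By (3), it suffices to show that $D_y(\pi(y)\pm T_1)\ge\delta+C_1$.

If this fails, there is a time $a$ such that $D_y(a)$ and $D_y(a+T_1)$ are both less than $\delta+C_1$. Then $T_1<2\delta+2C_1$, so $\delta>R$. Move a vertex of $\ell(a)$ towards $y$, to obtain $u\in X$ with
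$$d(u,\ell(a))\le R+1,\qquad d(y,u)\le D_y(a)-R<\delta-C_0.$$
Let $v\in\ell(a+T_1)$. By Lemma 3.3, the normal path from $u$ to $v$ has a point $q$ within $C_0$ of $\ell(a+T)$. Then $d(y,q)\ge\delta-C_0>d(y,u)$, and Proposition 1.5(a) gives
$$d(y,v)\ge d(y,q)+d(q,v)\ge\delta+T_1-T-2C_0-1\ge\delta+C_1.$$
This contradicts $d(y,v)\le D_y(a+T_1)$.

*Step 2. There is $C_2$ such that, if $\pi(y')-\pi(y)\ge C_2$, then*
$$d(y,y')\ge\delta(y)+\delta(y')+\pi(y')-\pi(y)-C_2.\tag{5}$$

Put $R_1=C_0+T_1+1$ and $T'=T(R_1+1)+R_1$. Let $a=\pi(y)$, $t=a+T'$ and $b=a+2T'$. Assume $b\le\pi(y')$, and choose $s\in\ell(b)$. By (4), it is enough to prove
$$d(y,s)+d(s,y')<d(y,y')+2R_1.$$

If this fails, the Helly property gives a vertex $v$ with
$$d(v,s)\le R_1,\qquad d(y,v)\le d(y,s)-R_1,\qquad d(y',v)\le d(y',s)-R_1.$$
Let $u\in\ell(a)$. The normal path from $u$ to $v$ has a point $q$ within $C_0$ of $\ell(t)$. By (4),
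$$d(y,q)\ge\delta(y)+T'-T_1-C_0>d(y,u).$$
So $d(y,v)\ge d(y,q)+d(q,v)$ by Proposition 1.5(a). As $d(y,s)\le\delta(y)+2T'$, it follows that $d(q,v)\le T'+T_1+C_0-R_1$.

Finally, $d(y',s)\le\delta(y')+\pi(y')-b$. Hence
$$D_{y'}(t)\le d(y',v)+d(v,q)+C_0\le\delta(y')+\pi(y')-t+T_1+2C_0-2R_1.$$
This contradicts (4), and proves (5).

An orbit $\langle g\rangle x$ is at finite Hausdorff distance from the geodesic $\ell$. By (4), its points nearest to $y$ are uniformly close to $\ell(\pi(y))$. By (5), $|\pi(y)-\pi(y')|$ is uniformly bounded when $d(y,y')\le d(y,\langle g\rangle x)$. So $g$ is strongly contracting. ∎

### 3.2 Staircases in a thick sheet

In this subsection and the next, $Y=Y(\ell)$ is a thick sheet and $\ell$ is generic. We first find a direction in $Y$ which is transverse to the shift.

**Lemma 3.5.** *For every $L$ there are $y_0,\dots,y_L\in Y$ such that both $(y_l)_l$ and $(S^{-l}y_l)_l$ are geodesics of $Y$.*

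*Proof.* Take $y\in Y$ such that the function $D(t)=d(y,S^t\ell)$ has a very large minimum. By (2),
$$D(t)=d(y(0),\ell(t))=d(\ell(0),y(-t)),$$
so Proposition 1.5(b) applies to $D$ in both directions.

Let $N$ be the least integer such that $D\le N$ on some interval of length $N$. It exists because $D$ is 1-Lipschitz, and it is at least $\min D$. After shifting $\ell$, assume that the interval is $[0,N]$.

We claim that $D(0)\ge N-3$. Otherwise Proposition 1.5(b) shows that the value $N$ can be taken on $[0,N]$ only at times $t\ge N-2$. Then $D\le N-1$ on $[-3,N-3]$, against the choice of $N$. By symmetry, $D(N)\ge N-3$ too.

Starting from $y_0=\ell$, we construct $y_1,\dots,y_N$ with $d(y_k,S^{-j}y)\le N-k$ for $0\le j\le N-k$. Given $y_k$, the balls
$$B(y_k,1),\qquad B(Sy_k,1),\qquad B(S^{-j}y,\,N-k-1)\quad(0\le j\le N-k-1)$$
satisfy the hypothesis of Proposition 2.9. Let $y_{k+1}$ be a common line. Then $y_N=y$.

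Both $(y_k)$ and $(S^{-k}y_k)$ are paths of $N$ steps from $y_0$, whose endpoints are at distance at least $N-3$. Along each of them, the distance from $y_0$ increases at all but at most 3 steps. If $N$ is large, there are $L$ consecutive steps at which both distances increase, and there both paths are geodesic. ∎

The next lemma will let us check geodesics locally.

**Lemma 3.6.** *Let $z,v,v'$ be lines of a sheet, with $d(v,v')=1$ and $d(z,v')=d(z,v)+1$. Then for every $c\in B(v',1)$,*
$$d(z,c)=\min_{q\in B(v,1)}\big(d(z,q)+d(q,c)\big).$$

*Proof.* If $c=z$, then $z=v$ and the claim is clear. Otherwise, since $d(z,v)\le d(z,c)$, Proposition 2.9 gives a line $q$ in $B(z,d(z,c)-1)\cap B(c,1)\cap B(v,1)$. ∎

**Construction of the element $g$.** Let $L$ be $10^{\beta_1}$ times the number of maximal components, and put $R=L+1$. In each maximal component $\mathcal C$ fix an $R$-absolute segment $w_{\mathcal C}:[-T,T]\to V$, with the same $T$ for all $\mathcal C$.

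Take $y_0,\dots,y_L$ as in Lemma 3.5. By Proposition 2.10(b), each $y_l$ is generic in a maximal component $\mathcal C_l$. So we can choose $h_l\in G$ and times $t_l$, with $t_{l+1}<t_l-2L-T$, such that
$$y_l(t_l+t)=h_l\,w_{\mathcal C_l}(t)\qquad(|t|\le T).$$
Attach to the index $l$ the component $\mathcal C_l$ and the partially defined function
$$h_l^{-1}c(t_l)\ \longmapsto\ \big(d(y_0,c)-l,\ \ d(S^ly_0,c)-l\big),\qquad c\in Y_1(y_l).$$
Its domain lies in the unit ball about $w_{\mathcal C_l}(0)$, and its values lie in $\{-1,0,1\}^2$. There are at most $L$ possibilities for these data, so two indices $i<j$ receive the same ones. Put
$$g=h_jh_i^{-1},\qquad m=j-i,\qquad n=t_i-t_j.$$
Then $n>2m$ and $n>T+L$. After shifting all the $y_l$, assume that $t_i=0$, and put $p=y_i(0)$. We have obtained two properties:

- $y_j(t-n)=g\,y_i(t)$ for $|t|\le T$.
- There is a bijection $c\mapsto\hat c$ from $Y_1(y_i)$ to $Y_1(y_j)$, with $\hat c(-n)=g\,c(0)$, such that
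$$d(y_0,\hat c)=d(y_0,c)+m,\qquad d(S^jy_0,\hat c)=d(S^iy_0,c)+m.\tag{6}$$

The pattern between $y_i$ and $y_j$ occurs only once in $Y$. We now show that it can be repeated any number of times in another sheet. Let $P=\bigcup_{l=0}^jY_1(y_l)$, which is contained in $Y_R(y_i)\cap Y_R(y_j)$.

**Proposition 3.7.** *For every $K$ there are a generic line with sheet $Y'$, and maps $P\to Y'$, $c\mapsto c^{(k)}$, for $0\le k\le K$, such that:*

(a) *$c^{(k)}(t-kn)=g^kc(t)$ for $-n\le t\le0$.*

(b) *For $l\le j$, the unit ball about $y_l^{(k)}$ is the image of $Y_1(y_l)$.*

*Proof.* For any line $c$ put $(\Phi c)(t)=g\,c(t+n)$. Thus $\Phi y_i$ and $y_j$ agree on $[-n-T,-n+T]$.

We construct generic lines $\ell_k$ which agree with $\Phi^ky_i$ on $(-\infty,-kn+T]$, starting from $\ell_0=y_i$. Suppose $\ell_k$ is given. By Lemma 2.8, for each $c\in P$ there is a line $\theta_k(c)\in Y_R(\ell_k)$ which agrees with $\Phi^kc$ on $(-\infty,-kn]$. By (2), $\theta_k$ preserves distances and $\theta_k(y_i)=\ell_k$.

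The line $\theta_k(y_j)$ is generic by Proposition 2.10(b). It shares with $\Phi^{k+1}y_i$ the $R$-absolute segment centered at $-(k+1)n$. Let $\ell_{k+1}$ follow $\Phi^{k+1}y_i$ up to that segment, and $\theta_k(y_j)$ afterwards.

Now let $Y'=Y(\ell_{K+1})$. We go down from $k=K$ to $k=0$, assuming that $Y'$ contains a line which agrees with $\ell_{k+1}$, hence with $\theta_k(y_j)$, on $[-(k+1)n-T,\infty)$. Every $\theta_k(c)$ is within $R$ of $\theta_k(y_j)$. By Lemma 2.8, it agrees on $[-(k+1)n,\infty)$ with a line $c^{(k)}\in Y'$. This gives (a). Since $n>T$, the line $y_i^{(k)}$ agrees with $\ell_k$ on $[-kn-T,\infty)$, so the induction continues.

For (b), note that $y_i^{(k)}$ and $\Phi^ky_i$ share the $R$-absolute segment centered at $-kn$. A line $e$ within 1 of $y_l^{(k)}$ is within $R$ of $y_i^{(k)}$. So by Lemma 2.8, $e(-kn)=g^kc(0)$ for some $c\in Y_R(y_i)$. By (2), $d(c,y_l)\le1$ and $e=c^{(k)}$. The opposite inclusion follows from (a) and (2). ∎

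From (a) and (2) we get
$$d(S^hc^{(k)},e^{(k)})=d(S^hc,e)\qquad(c,e\in P,\ \ 0\le h\le n).\tag{7}$$
Also $\hat c^{(k)}=c^{(k+1)}$ for $c\in Y_1(y_i)$, because these two lines agree at time $-(k+1)n$. Put $z_k=y_i^{(k)}$. Then
$$z_{k+1}=y_j^{(k)},\qquad z_k(-kn)=g^kp.$$

**Proposition 3.8.** *Let $0\le l\le k\le K$. Then $d(S^hz_l,z_k)\le(k-l)m$ for $0\le h\le(k-l)m$, with equality at both ends of this range.*

*Proof.* Concatenating the paths $y_i^{(r)},\dots,y_j^{(r)}$, for $l\le r<k$, gives a path of length $(k-l)m$ from $z_l$ to $z_k$. By (7), each of its steps $v,v'$ satisfies $d(v,v')=d(Sv,v')=1$. This gives the upper bound.

Let $z=y_0^{(0)}$. We claim that, for $0\le k\le K$, $i\le r\le j$ and $c\in Y_1(y_r)$,
$$d(z,c^{(k)})=d(y_0,c)+km,\qquad d(S^{r+km}z,c^{(k)})=d(S^ry_0,c)+km.\tag{8}$$
For $k=0$ this is (7). The passage from $(k,j)$ to $(k+1,i)$ follows from (6), since $\hat c^{(k)}=c^{(k+1)}$.

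It remains to pass from $(k,r)$ to $(k,r+1)$. Both $y_{r+1}$ and $S^{-1}y_{r+1}$ belong to $Y_1(y_r)$. So (7) and (8) show that the hypothesis of Lemma 3.6 holds in $Y'$ for the two triples
$$\big(z,\ y_r^{(k)},\ y_{r+1}^{(k)}\big)\qquad\text{and}\qquad\big(S^{r+1+km}z,\ Sy_r^{(k)},\ y_{r+1}^{(k)}\big).$$
Using Proposition 3.7(b), (7) and (8), we obtain for $c\in Y_1(y_{r+1})$
$$d(z,c^{(k)})=km+\min_{q\in Y_1(y_r)}\big(d(y_0,q)+d(q,c)\big),$$
$$d(S^{r+1+km}z,c^{(k)})=km+\min_{q\in Y_1(y_r)}\big(d(S^{r+1}y_0,Sq)+d(Sq,c)\big).$$
By Lemma 3.6, now applied in $Y$, the two minima are $d(y_0,c)$ and $d(S^{r+1}y_0,c)$. This proves (8).

Taking $r=i$ and $c=y_i$ gives $d(z,z_k)=d(S^{i+km}z,z_k)=i+km$ for all $k$. The two equalities in the statement follow by the triangle inequality. ∎

### 3.3 A thick sheet yields a large centralizer

**Theorem 3.9.** *The element $g$ constructed in §3.2 has infinite order and is not isolated.*

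*Proof.* For any $K$ we have
$$d(p,g^Kp)=d(z_0(0),z_K(-Kn))\ge K(n-m).$$
So $g$ has infinite order, and $\|g\|\ge n-m>m$.

Fix $K$. For $0\le l\le K/2$ put
$$N_l=(K-l)m,\qquad D_l(t)=d(z_l(t),z_K(0))=d(z_l(0),z_K(-t)).$$
By Proposition 3.8, $D_l\le N_l$ on $[0,N_l]$, with equality at both ends. There are two cases.

*Case 1. For every $l\le K/2$ we have $D_l\ge N_l-2$ on $[0,N_l]$.* Let $h=\lfloor Km/2\rfloor$ and $y=z_K(-h)$. If $0\le l\le h/n$, then $l\le K/2$ and $0\le h-ln\le N_l$. Hence
$$d(y,g^lp)=D_l(h-ln)$$
is within 2 of $(K-l)m$. So the slope $-m$ occurs on an interval of length $\lfloor h/n\rfloor$.

*Case 2. For some $l\le K/2$, the function $D_l$ takes a value at most $N_l-3$ on $[0,N_l]$.* Apply Proposition 1.5(b) along $z_l$ and along $z_K$. This gives
$$D_l(t)\ge t-2\quad(t\ge N_l),\qquad\qquad D_l(-t)\ge N_l+t-2\quad(t\ge0).$$
The first inequality yields
$$d(g^lp,g^Kp)=D_l((K-l)n)\ge(K-l)n-2.\tag{9}$$
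Now let $y=z_K(0)$ and $l\le k\le K$. The second inequality yields
$$d(y,g^kp)\ge D_l(-kn)-d(z_l,z_k)\ge(K-k)m+kn-2.$$
On the other hand, $d(y,g^kp)\le d(z_K,z_k)+kn=(K-k)m+kn$. So the slope $n-m$ occurs on an interval of length at least $K/2$.

One of the two cases occurs for arbitrarily large $K$. If it is the first, put $\alpha=m$. If it is the second, put $\alpha=n-m$, and note that $\|g\|\ge n$ by (9). In either case $0<\alpha<\|g\|$, and the slope $\pm\alpha$ occurs on arbitrarily long intervals. By Corollary 2.4, $g$ is not isolated. ∎

### 3.4 Consequences for Helly groups

The two cases can now be put together.

**Theorem 3.10.** *Let $G$ be an infinite group acting properly and cocompactly on a Helly graph. Then $G$ contains a strongly contracting element or a subgroup isomorphic to $\mathbb Z^2$.*

*Proof.* Suppose that $G$ contains no $\mathbb Z^2$. By Lemma 2.2, every element of infinite order is isolated. Take a generic line. Its sheet cannot be thick, by Theorem 3.9. So it is thin, and Proposition 3.2 gives a periodic line with a thin sheet. The element translating that line has infinite order, so it is isolated. By Theorem 3.4 it is strongly contracting. ∎

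**Corollary 3.11.** *A Helly group with no $\mathbb Z^2$ subgroup is virtually cyclic or acylindrically hyperbolic. Thus any counterexample to flat closing among Helly groups must be acylindrically hyperbolic.*

*Proof.* Combine Theorem 3.10 with the result of [BBF, Os] recalled in §1.3. Finite and virtually cyclic groups are hyperbolic. ∎

**Corollary 3.12.** *An infinite Helly group contains $\mathbb Z^2$ in each of the following cases:*

1. *It has no Morse element.*
2. *It is quasi-isometric to a product of two unbounded connected graphs.*
3. *It is simple.*
4. *It is neither virtually cyclic nor SQ-universal.*

*Proof.* Strongly contracting elements are Morse, and a product of two unbounded connected graphs has no bi-infinite Morse quasi-geodesic. This gives 1 and 2. Acylindrically hyperbolic groups are SQ-universal [DGO, Os], so 4 follows from Corollary 3.11. An infinite finitely generated simple group satisfies 4. ∎
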